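# A Polylogarithmic Recourse Bound for Online Difference Constraints

Claude

*Autonomous unpublished manuscript*

**Abstract.** Systems of difference constraints $x_v-x_u\le c$ underlie shortest paths, scheduling and temporal reasoning. In the online problem, $m$ constraints with integer weights $|c|\le W$ on $n$ variables arrive one by one, and an exact solution must be kept at all times. The problem has been studied since the 1990s, yet we know of no bound on the total number of value changes better than the trivial $O(\min\{mn,n^2W\})$. We give a deterministic algorithm that makes $O(n\log^7(nW))$ changes, and a variant that changes each variable $O(\log^8(nW))$ times. This is optimal up to the power of the logarithm. With randomization, a polylogarithmic amortized bound holds for arbitrary monotone constraints on two variables.

## 1. Introduction

A difference constraint is an inequality $x_v-x_u\le c$. Read as an arc from $u$ to $v$ of length $c$, it turns a system of constraints into a weighted digraph. The solutions are the feasible potentials of this digraph, and they certify that it has no negative cycle. Finding one solution is a textbook task. Much less is known about how often a solution has to be revised while the system grows. We show that polylogarithmically many revisions per variable suffice, however many constraints arrive.

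The model is as follows. A set $V$ of $n\ge2$ variables and an integer $W\ge1$ are known in advance. In turn $t\in\{1,\dots,m\}$ a constraint $x_v-x_u\le c$ arrives, where $u\ne v$ and $c$ is an integer with $|c|\le W$. We write $C_t$ for the system of the first $t$ constraints. We assume that every $C_t$ is feasible, since a constraint that destroys feasibility can be recognized and rejected. Repeated constraints are ignored, so $m\le n^2(2W+1)$.

After each turn the algorithm outputs an integer solution of $C_t$. It pays one unit for every variable whose value differs from the previous turn. The total payment is its *recourse*. The question is whether the recourse can be nearly linear in $n$.

## 2. Motivation and Related Work

Think of the variables as the starting times of events, and of the constraints as minimum and maximum delays between them. This is a simple temporal network [DMP91]. Once a schedule is announced, every rescheduled event causes trouble, whether it moves by a minute or by a day. Growing systems of this kind also arise in solvers for difference logic [CM06].

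Ramalingam, Song, Joskowicz and Miller [RSJM99] repair the solution in $O(m+n\log n)$ time per constraint, and a repair may change $\Omega(n)$ variables. Alternatively, one can keep the largest non-positive solution, whose coordinates only decrease and stay above $-nW$. This gives recourse $O(\min\{mn,n^2W\})$, and we know of no better published bound for general systems. For polynomially bounded weights, Chen et al. [CKL+24] detect the first infeasible turn in almost-linear total time, but they do not maintain a solution.

The number of changes has been examined explicitly for $c=-1$, where the problem is to keep a topological order. Haeupler et al. [HKM+12] show that local algorithms need $\Omega(n\sqrt m)$ vertex moves. They point out the gap between this and the general $\Omega(n\log n)$ lower bound of [RR94]. Bhattacharya and Kulkarni [BK20] obtain $\tilde O(m^{4/3})$ in expectation. Our subject is the general problem. It has cycles and forced equalities, and its numerical values cannot be replaced by an order.

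Our approach is related to the work of Bosek, Leniowski, Sankowski and Zych-Pawlewicz [BLSZ17] on online matchings in trees. They bound the cost of a turn by the value of a mini-max game, which is monotone in time and independent of the maintained solution. They then generalize small-to-large charging by applying it on each of many levels. We borrow the idea of a solution-independent measure charged over many levels; ours is the value of a different game.

Several other ingredients are also borrowed. Metrics of negative type are standard relaxations of directed cut problems [ACMM05]. Our exponential weights resemble the clustering of [MPX13]. Following a central point of a shrinking convex set is familiar from nested convex body chasing [ABC+19]. We also use Lipschitz extension and truncation [McS34, AF84], a binary-counter schedule [BS80], and iterative reweighting [Wel88]. The main new step is Lemma 8.

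Our results concern recourse. The algorithms run in time polynomial in $n$ and $W$, which is only pseudo-polynomial for large weights. We do not determine the best power of the logarithm.

## 3. The mini-max game

We prove the following.

**Theorem 1.** *There is a deterministic online algorithm for difference constraints with recourse $O(n\log^7(nW))$. There is also one that changes each variable $O(\log^8(nW))$ times. Both run in time polynomial in $n$ and $W$.*

We first measure how much freedom $C_t$ leaves, with no reference to the current output. The first player proposes a fractional solution and a metric, which says how far the values may be shifted against each other. The second player then clusters the metric space on every scale. The first player wants small clusters and the second wants large ones.

A pseudometric $\tau$ is of *negative type* if $\tau(p,q)=\|z_p-z_q\|^2$ for some Euclidean vectors $z_p$. Equivalently, $\sum_{p,q}a_pa_q\tau(p,q)\le0$ whenever $\sum_pa_p=0$.

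**Definition 1.** Let $P$ be a set of $U\ge8$ *points*, and let $o:P\times P\to\mathbb Z$ be fixed, with $o(p,p)=0$. A *layout* is a pair $L=(y,\tau)$. Here $y:P\to[0,U]$, the function $\tau$ is a pseudometric of negative type on $P$ with values at most $U$, and
$$|y(p)-y(q)+o(p,q)|\le6\tau(p,q)\qquad\text{for all }p,q.\tag{1}$$

Layouts form a compact convex set. Throughout, $\lambda=\lceil\ln U\rceil$.

For difference constraints we take $N=8nW$ and $P=V\times\mathbb Z_N$, so $U=nN\ge m$. The point $(v,a)$ represents $x_v+a$ on a circle of length $N$. We let $o((u,a),(v,b))$ be the representative of $a-b$ in $(-N/2,N/2]$. A *shift* adds the same element of $\mathbb Z_N$ to all second coordinates. The *orbit* of $v$ is $\{v\}\times\mathbb Z_N$.

**Definition 2.** A layout *fits* $C_t$ if $y$ and $\tau$ are invariant under shifts and every constraint $x_v-x_u\le c$ of $C_t$ satisfies
$$\tau((u,c),(v,0))\le c+y(u)-y(v).\tag{2}$$
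Here $y(v)$ is the value of $y$ on the orbit of $v$. The set of layouts that fit $C_t$ is denoted by $K_t$.

The sets $K_0\supseteq K_1\supseteq\cdots$ are compact and convex. The next lemma shows in particular that they are nonempty.

**Lemma 2.** *There is $L_t^\circ\in K_t$ such that every pair of points has distance at least $1/(4U)$ in $L_t^\circ$, or has distance $0$ in every layout of $K_t$.*

*Proof.* See Appendix A. ∎

We now define the payoff. Put
$$\eta(\xi)=-\xi\ln\xi,\qquad\varphi(\xi)=\frac{\xi}{\xi+\lambda},\qquad\theta=\frac1{28\lambda^2},$$
with $\eta(0)=0$. For a positive semidefinite matrix $M$, let $S(M)=\operatorname{tr}\eta(M)$ be its von Neumann entropy. This function is concave.

**Definition 3.** A *level* is a number $r=2^j$, $j\in\mathbb Z$, with $U^{-5}\le r\le2U$. A *clustering* is a matrix $\pi=(\pi_{pw})_{p,w\in P}$ whose entries are at least $U^{-7}$ and whose rows sum to $1$. Given a layout, a level and a clustering, let
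$$d_{pw}=\frac{\tau(p,w)}r,\qquad\delta_{pw}=\frac{y(p)-y(w)+o(p,w)}{6r},$$
$$M_w(p,q)=\sqrt{\pi_{pw}\pi_{qw}}\;\frac{d_{pw}+d_{qw}-d_{pq}}2,\qquad B_w=S(M_w)+\sum_p\pi_{pw}d_{pw}\ln\pi_{pw}.$$
The *payoff* on level $r$ is
$$Q_r(L,\pi)=\sum_{p,w}\pi_{pw}\Big(\ln\pi_{pw}+d_{pw}+\varphi(d_{pw}+\delta_{pw})+\varphi(d_{pw}-\delta_{pw})\Big)+\theta\sum_wB_w.$$
Finally, let $\Phi(L)=\sum_r\min_\pi Q_r(L,\pi)$ and $\operatorname{val}_t=\max_{L\in K_t}\Phi(L)$.

The payoff is well defined, since $|\delta_{pw}|\le d_{pw}$ by (1), and $M_w$ is the Gram matrix of the vectors $\sqrt{\pi_{pw}/r}\,(z_p-z_w)$.

One can read $\pi_{pw}$ as the share of $p$ assigned to a cluster around $w$. The terms $\ln\pi_{pw}+d_{pw}$ make each point spread over its neighbourhood. The terms with $\varphi$ will detect changes of $y$, and the terms $B_w$ will detect changes of $\tau$.

**Lemma 3.** *The function $\Phi$ is continuous and concave, and $|\Phi|=O(U\lambda^2)$.*

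*Proof.* See Appendix A. ∎

As the sets $K_t$ are nested, we get the following.

**Observation 4.** *The value $\operatorname{val}_t$ is non-increasing in $t$, and it drops by $O(U\lambda^2)$ in total.*

**Definition 4.** Choose $L_t^*\in K_t$ with $\Phi(L_t^*)\ge\operatorname{val}_t-1/U$. The *centre* in turn $t$ is
$$L_t=(y_t,\tau_t)=(1-U^{-3})L_t^*+U^{-3}L_t^\circ.$$

**Lemma 5.** *A rational centre can be computed in time polynomial in $U$.*

*Proof.* See Appendix A. ∎

## 4. Unstable pairs

The centre may move all its coordinates in every turn, so we cannot afford to output $y_t$. In this section we show that a small drop of the value leaves the relative position of almost all points nearly unchanged.

For a concave function $F$, write
$$\operatorname{gap}_F(a,b)=F\Big(\frac{a+b}2\Big)-\frac{F(a)+F(b)}2\ \ge0.$$
For a function of one real variable,
$$-F''\ge\kappa\text{ between }a\text{ and }b\quad\Longrightarrow\quad\operatorname{gap}_F(a,b)\ge\kappa(a-b)^2/8.\tag{3}$$

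**Definition 5.** Let $L'=(y',\tau')$ and $L''=(y'',\tau'')$ be layouts, and put $\tau=(\tau'+\tau'')/2$ and $\Delta=y'-y''$. A pair $\{p,q\}$ is *$\varepsilon$-unstable* if

- (a) $|\tau'(p,q)-\tau''(p,q)|>\varepsilon\tau(p,q)$, or
- (b) $|\Delta(p)-\Delta(q)|>\varepsilon\tau(p,q)$.

By (1), a pair with $\tau(p,q)=0$ is never unstable.

We want every unstable pair to show up in the payoff. The first step is that the second player cannot afford to separate two close points.

**Lemma 6.** *Suppose that $\pi$ minimizes $Q_r(L,\cdot)$ and $\tau(p,q)\le r$. Then*
$$\sum_{w:\,d_{pw}\le2\lambda}\min\{\pi_{pw},\pi_{qw}\}\ge\gamma,\qquad\text{where }\gamma=e^{-5}/16.$$

*Proof.* See Appendix B. ∎

We also need two classical properties of the relative entropy $D(X\|Y)=\operatorname{tr}X(\ln X-\ln Y)$ of positive semidefinite matrices.

**Fact 7** ([Lin74, Lin75]). *The function $D$ is jointly convex. It does not increase when both arguments are replaced by their diagonal parts in a common orthonormal basis.*

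With $M=(M'+M'')/2$ we have $\operatorname{gap}_S(M',M'')=\frac12D(M'\|M)+\frac12D(M''\|M)$. Hence for any orthonormal vectors $f_1,f_2,\dots$, which we may complete to a basis,
$$\operatorname{gap}_S(M',M'')\ge\sum_i\operatorname{gap}_\eta\big(f_i^\top M'f_i,\ f_i^\top M''f_i\big).\tag{4}$$

**Lemma 8.** *Suppose that every nonzero distance in $L=(L'+L'')/2$ is at least $U^{-5}$. If there are $k$ pairwise disjoint $\varepsilon$-unstable pairs, then*
$$\operatorname{gap}_\Phi(L',L'')=\Omega(k\varepsilon^2/\lambda^2).$$

*Proof.* On each level fix a clustering $\pi^r$ that is optimal against $L$. The second player may also use it against $L'$ and $L''$, so
$$\operatorname{gap}_\Phi(L',L'')\ge\sum_r\operatorname{gap}_{Q_r(\cdot,\pi^r)}(L',L'').$$
For a fixed clustering, $d$, $\delta$ and $M_w$ are affine in the layout. Every term of $Q_r$ is therefore concave and contributes a nonnegative gap.

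Assign each of the $k$ pairs $\{p,q\}$ to the level with $r/2<\tau(p,q)\le r$. We find a separate contribution of $\Omega(\varepsilon^2/\lambda^2)$ for each pair. Below $\pi=\pi^r$, and unprimed quantities refer to $L$.

*Case (a).* For each $w$ consider the unit vector
$$f=\frac{\sqrt{\pi_{qw}}\,\mathbf e_p-\sqrt{\pi_{pw}}\,\mathbf e_q}{\sqrt{\pi_{pw}+\pi_{qw}}}.$$
A direct calculation gives
$$f^\top M_wf=\alpha d_{pq},\qquad\text{where }\alpha=\frac{\pi_{pw}\pi_{qw}}{\pi_{pw}+\pi_{qw}}\ge\frac12\min\{\pi_{pw},\pi_{qw}\},$$
and likewise in $L'$ and $L''$. Disjoint pairs give orthogonal vectors, so their contributions add up in (4).

The numbers $\alpha d'_{pq}$ and $\alpha d''_{pq}$ are at most $2\alpha d_{pq}$ and differ by more than $\varepsilon\alpha d_{pq}$. Since $-\eta''(\xi)=1/\xi$, inequality (3) bounds their gap from below by $\varepsilon^2\alpha d_{pq}/16\ge\varepsilon^2\alpha/32$. Summing over $w$ and using Lemma 6, the pair contributes at least $\theta\gamma\varepsilon^2/64$.

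*Case (b).* Take any $w$ with $d_{pw}\le2\lambda$. Then $d_{qw}\le3\lambda$, and
$$\big|(\delta'_{pw}-\delta''_{pw})-(\delta'_{qw}-\delta''_{qw})\big|=\frac{|\Delta(p)-\Delta(q)|}{6r}>\frac\varepsilon{12}.$$
So $|\delta'_{iw}-\delta''_{iw}|>\varepsilon/24$ for some $i\in\{p,q\}$. For one choice of sign, the numbers $d'_{iw}\pm\delta'_{iw}$ and $d''_{iw}\pm\delta''_{iw}$ then differ by more than $\varepsilon/24$.

Both numbers lie in $[0,4d_{iw}]\subseteq[0,12\lambda]$, where $-\varphi''\ge2/(13^3\lambda^2)$. By (3), the corresponding term of $Q_r$ has gap $\Omega(\pi_{iw}\varepsilon^2/\lambda^2)$. By Lemma 6, the sum over $w$ is $\Omega(\varepsilon^2/\lambda^2)$. Disjoint pairs use different terms. ∎

Thus, after the points of a maximal family of disjoint unstable pairs are removed, *every* remaining pair is stable. This is what will let us satisfy all constraints exactly.

## 5. The proof

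We begin with an easy special case, which explains the choice of the game.

**Lemma 9.** *If only equalities $x_v-x_u=c$ arrive, a solution can be kept with at most $\log_2n$ changes per variable.*

*Proof.* By feasibility, a violated equality joins two connected components. Translate the smaller one. Whenever a variable changes, its component at least doubles. ∎

Inequalities raise two difficulties. First, components are not rigid, and their freedom may shrink gradually without any merging. Second, a small repair may pass through tight constraints and reach many variables.

The game addresses the first difficulty. If $Q_r$ had only the terms $\ln\pi_{pw}+d_{pw}$, its minimum over all stochastic matrices would be $-\sum_p\ln\sum_we^{-\tau(p,w)/r}$. The inner sum is a smoothed size of the component of $p$ on level $r$. So $\Phi$ is a version of the potential behind Lemma 9, summed over all levels.

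For the second difficulty we keep a function $h_t$ whose error $h_t-y_t$ is Lipschitz with respect to $\tau_t$. Each repair increases the Lipschitz constant a little. We therefore arrange that $h_t$ is only logarithmically many repairs away from $h_0$.

**Definition 6.** Let $H=O(\lambda)$ be the number of binary digits of $U^2$, and let $\varepsilon=1/(6H)$. For $t\ge1$, let $\operatorname{low}(t)$ be the largest power of two dividing $t$. The *parent* of $t$ is $\operatorname{par}(t)=t-\operatorname{low}(t)$. Let $Y_t$ be the union of a maximal family of disjoint $\varepsilon$-unstable pairs for $L_{\operatorname{par}(t)}$ and $L_t$.

The next three statements use only that the $K_t$ are nested compact convex sets of layouts, that Lemma 2 holds, and that $m\le U^2$. For later use we allow the values and centres to be defined with $\Psi=\Phi+E$ in place of $\Phi$, where $E$ is continuous and concave. In this section $E=0$.

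**Lemma 10.** *If $\Psi$ varies by at most $R\ge U$ on $K_0$, then*
$$\sum_t\operatorname{gap}_\Psi(L_{\operatorname{par}(t)},L_t)=O(\lambda R)\qquad\text{and}\qquad\sum_t|Y_t|=O(\lambda^5R).$$

*Proof.* By concavity, $\Psi(L_t)\ge\operatorname{val}_t-\beta$ with $\beta=1/U+R/U^3$. Let $s=\operatorname{par}(t)$. The midpoint of $L_s$ and $L_t$ lies in $K_s$, so
$$\operatorname{gap}_\Psi(L_s,L_t)\le\tfrac12(\operatorname{val}_s-\operatorname{val}_t)+\beta.$$
For a fixed value of $\operatorname{low}(t)$, the intervals $(\operatorname{par}(t),t]$ are disjoint. By monotonicity, the drops of the value over them sum to at most $R$. The total gap is thus at most $HR/2+U^2\beta=O(\lambda R)$.

By Lemma 2, each pair has distance at least $U^{-4}/4\ge2U^{-5}$ in $L_s$, or distance $0$ in both $L_s$ and $L_t$. So Lemma 8 applies and gives $|Y_t|=O(\lambda^2/\varepsilon^2)\operatorname{gap}_\Phi(L_s,L_t)$. Finally, $\operatorname{gap}_\Phi\le\operatorname{gap}_\Psi$ and $1/\varepsilon=O(\lambda)$. ∎

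**Definition 7.** Fix $P'\subseteq P$. For $t\ge1$ and $s=\operatorname{par}(t)$, suppose that $X_t\subseteq P'$ meets every pair inside $P'$ that is $\varepsilon$-unstable for $L_s$ and $L_t$. Put $\Lambda_0=0$ and $\Lambda_t=\Lambda_s+3\varepsilon$. Define functions on $P'$ by $h_0=y_0$ and
$$h_t(p)=y_t(p)+\min_{q\in P'\setminus X_t}\big(h_s(q)-y_t(q)+\Lambda_t\tau_t(p,q)\big).$$
If $X_t=P'$, let $h_t=y_t$.

Passing to the parent removes one nonzero binary digit. Hence $\Lambda_t\le3\varepsilon H=1/2$.

**Lemma 11.** *The function $h_t-y_t$ is $\Lambda_t$-Lipschitz with respect to $\tau_t$. For $t\ge1$, the functions $h_t$ and $h_{\operatorname{par}(t)}$ agree outside $X_t$.*

*Proof.* We use induction on $t$. The cases $t=0$ and $X_t=P'$ are trivial. Let $s=\operatorname{par}(t)$ and $g=h_s-y_t$, and take $p,q\in P'\setminus X_t$.

This pair is stable. Its distance in the midpoint layout is therefore at most $2\tau_t(p,q)$, and $\tau_s(p,q)\le(1+2\varepsilon)\tau_t(p,q)$. Writing $g=(h_s-y_s)+(y_s-y_t)$, we obtain
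$$|g(p)-g(q)|\le\big(\Lambda_s(1+2\varepsilon)+2\varepsilon\big)\tau_t(p,q)\le\Lambda_t\tau_t(p,q).$$
So for $p\notin X_t$ the minimum in Definition 7 is attained at $q=p$, and $h_t(p)=h_s(p)$. Moreover, $h_t-y_t$ is a minimum of $\Lambda_t$-Lipschitz functions. ∎

**Observation 12.** *If $h_t(p)\ne h_{t-1}(p)$, then $p\in X_t$, or $p\in X_i$ for some $i$ with $i+\operatorname{low}(i)=t$.*

*Proof.* In the sequence $t-1,t-2,t-4,\dots,t-\operatorname{low}(t)$, each term is the parent of the previous one. The last term is $\operatorname{par}(t)$, and every other term $i$ satisfies $i+\operatorname{low}(i)=t$. Apply Lemma 11 along this sequence and to $t$. ∎

These statements give the first part of Theorem 1.

**Theorem 13.** *An integer solution of $C_t$ can be maintained deterministically, in time polynomial in $n$ and $W$, with recourse $O(n\log^7(nW))$.*

*Proof.* Take $P'=P$, and let $X_t$ be the union of those orbits that have at least half of their points in $Y_t$. Then $|X_t|\le2|Y_t|$. If $\{p,q\}$ is unstable, so are its $N$ shifts, and each of them meets $Y_t$. Hence $p$ or $q$ lies in $X_t$, as Definition 7 requires.

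Since $X_t$, $y_t$ and $\tau_t$ are invariant under shifts, so is $h_t$, by induction. In turn $t$ we output $x_v=\lfloor h_t(v)\rfloor$. For any constraint $x_v-x_u\le c$ of $C_t$, Lemma 11 and (2) give
$$h_t(v)-h_t(u)\le y_t(v)-y_t(u)+\tau_t((u,c),(v,0))\le c.$$
As $c$ is an integer, rounding down preserves this inequality.

By Observation 12, each $X_t$ is charged in at most two turns, and it consists of $|X_t|/N$ orbits. By Lemmas 3 and 10, the recourse is at most
$$\frac4N\sum_t|Y_t|=O(U\lambda^7/N)=O(n\log^7(nW)).$$
The running time follows from Lemma 5. The numbers have polynomial length, because $h_t$ is obtained from the centres in at most $H$ steps. ∎

*Proof of Theorem 1.* It remains to bound the changes of a single variable. Let $T$ be the bound of Theorem 13 for $2n$ variables, and put $b=\lceil2T/n\rceil$. We run that algorithm on $2n$ auxiliary variables. Initially each $v\in V$ has one of them as its *copy* and takes its value. The other $n$ form a reserve.

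Each constraint on $u$ and $v$ is imposed on all pairs of their copies, including copies created later. The auxiliary system stays feasible, since all copies of a variable may be equal. If every $x_v$ lies between the smallest and the largest value of its copies, then $x$ solves $C_t$.

While some $x_v$ lies outside this range, we *refresh* $v$. In every $b$-th refresh of $v$ we first double its number of copies, using the reserve. In every refresh we then set $x_v$ to a median value of its copies.

While $v$ has $k$ copies, at least $k/2$ of them must change before each refresh of $v$. A doubling that takes $k$ variables from the reserve is thus preceded by $bk/2$ changes, and no change is counted twice. The total demand on the reserve is at most $2T/b\le n$, so it never runs out. Hence $v$ is doubled at most $\log_2(2n)$ times, and it is refreshed $O(b\log n)=O(\log^8(nW))$ times. ∎

## 6. Consequences

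Logarithmic dependence on both parameters is necessary. This follows by combining the usual merging argument with binary search.

**Observation 14.** *If $n$ and $W$ are powers of two, then every randomized algorithm has expected recourse at least $\frac n4\log_2n\log_2W$ on some input.*

*Proof.* We keep the variables in blocks of equal size, with all differences inside a block fixed. In each of $\log_2n$ rounds we pair up the blocks. For each pair, choose representatives $u,v$ and impose $0\le x_v-x_u\le W-1$. Then halve this range $\log_2W$ times, keeping a random half each time.

Each halving excludes the current difference with probability $1/2$. In that case all variables of one of the two blocks must change. So a round costs at least $\frac n4\log_2W$ in expectation. ∎

Through the face potentials of planar flows [KNK93], Theorem 1 also applies to matchings under edge deletions.

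**Corollary 15.** *Suppose that edges of an $n$-vertex planar bipartite graph are deleted online, and that a perfect matching always remains. Then one can be maintained so that each edge enters or leaves it $O(\log^8n)$ times.*

*Proof.* Fix an embedding and a perfect matching $M_0$ of the initial graph, and direct all edges towards one colour class. The integer circulations are exactly the functions $e\mapsto x_{\mathrm{left}(e)}-x_{\mathrm{right}(e)}$, where $x$ assigns integers to faces. Perfect matchings are therefore the functions
$$f(e)=\mathbf 1[e\in M_0]+x_{\mathrm{left}(e)}-x_{\mathrm{right}(e)}$$
with $0\le f\le1$. Deleting $e$ adds the constraint $f(e)\le0$. These are difference constraints with $W=1$, and each $f(e)$ depends on at most two variables. ∎

Finally, let the variables range over $\{0,\dots,W\}$. A *monotone constraint* is an implication $x_u\ge a\Rightarrow x_v\ge b$ with $0\le a,b\le W+1$, where $u=v$ is allowed. Conjunctions of these express $x_v\ge f(x_u)$ for every non-decreasing $f$. In particular, they express the monotone integer programs with two variables per inequality of [HN94].

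A deterministic algorithm now needs $nW$ changes, since the adversary can forbid the current value $a$ of $x_v$ by $x_v\ge a\Rightarrow x_v\ge a+1$. Randomization removes this obstacle.

**Theorem 16.** *There is a randomized online algorithm with expected recourse $O(n\log^{10}(nW))$ on every feasible sequence of monotone constraints fixed in advance.*

*Proof.* See Appendix C. ∎

## Appendix A. The mini-max game

**Proof of Lemma 2.** Shortest path distances give an integer solution of $C_t$ with values in $[1,(n-1)W+1]$. Draw an arc $u\to v$ for every tight constraint $x_v-x_u\le c$. Give the strong components distinct numbers from $\{0,\dots,n-1\}$, decreasing along the arcs between components. Add $i/n$ to the variables of component $i$.

The result is a real solution $x\in[1,N/4]^V$. Each constraint either has slack at least $1/n$ or lies on a cycle of tight constraints.

Let $\rho((u,a),(v,b))$ be the distance between $x_u+a$ and $x_v+b$ on the circle $\mathbb R/N\mathbb Z$. It is of negative type, being half the squared $L_2$ distance between the indicators of the half-circles that start at these two positions. Define
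$$L_t^\circ=(x,\tau^\circ),\qquad\tau^\circ=\frac\rho2+\frac{\mathbf 1[\rho\ne0]}{4n}.$$
The second summand is also a pseudometric of negative type.

For $p=(u,a)$ and $q=(v,b)$, the number $z=|x_u-x_v+o(p,q)|$ is at most $3N/4$. So $\rho(p,q)=\min\{z,N-z\}\ge z/3$, which proves (1). For the pair of points in (2), $\rho$ is at most the slack of the constraint, and this slack is $0$ or at least $1/n$. This proves (2).

Nonzero distances in $L_t^\circ$ are at least $1/(4n)$. Suppose now that $\rho((u,a),(v,b))=0$. Then $u$ and $v$ lie in one strong component, and $b\equiv a+x_u-x_v\pmod N$. Each arc inside this component lies on a cycle of total weight zero, so it is tight in every real solution. In a layout that fits $C_t$, the vector $y$ is such a solution, so (2) forces distance $0$ along each of these arcs. Shift invariance and the triangle inequality give $\tau((u,a),(v,b))=0$. ∎

The remaining proofs need some control over $B_w$.

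**Claim 17.** *For a fixed layout and level, $B_w$ is a differentiable convex function of the clustering, and*
$$-14\lambda d_{pw}\le\frac{\partial B_w}{\partial\pi_{pw}}\le1,\qquad B_w=\sum_p\pi_{pw}\frac{\partial B_w}{\partial\pi_{pw}}.$$

*Proof.* We omit the index $w$. Let $\psi_p=(z_p-z_w)/\sqrt r$, so that $\|\psi_p\|^2=d_p\le U^6$. The operator $G=\sum_p\pi_p\psi_p\psi_p^\top$ is positive definite on the span of the $\psi_p$, and it has the same nonzero eigenvalues as $M_w$. Differentiating $\operatorname{tr}\eta(G)$ on this span gives
$$\frac{\partial B}{\partial\pi_p}=d_p\ln\pi_p-\psi_p^\top(\ln G)\psi_p.$$
Multiplying by $\pi_p$ and summing proves the identity. The lower bound follows from $\pi_p\ge U^{-7}$ and $\operatorname{tr}G\le U^7$.

For the upper bound we may assume $d_p>0$. From $G\succeq\pi_p\psi_p\psi_p^\top$ we get $\psi_p^\top G^{-1}\psi_p\le1/\pi_p$. Jensen's inequality in an eigenbasis of $G$ gives
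$$\psi_p^\top(\ln G)\psi_p\ge-d_p\ln\frac{\psi_p^\top G^{-1}\psi_p}{d_p}\ge d_p\ln(\pi_pd_p).$$
So the derivative is at most $\eta(d_p)\le1$.

Finally, $B=\sum_p\big(D(\pi_p\psi_p\psi_p^\top\|G)+\pi_p\eta(d_p)\big)$, which is convex by Fact 7. ∎

**Proof of Lemma 3.** Each $Q_r$ is continuous on a compact domain and concave in $L$. Both properties pass to the minimum over $\pi$.

By Claim 17, $\theta\sum_wB_w\ge-\sum_{p,w}\pi_{pw}d_{pw}$. Hence $Q_r\ge\sum_{p,w}\pi_{pw}\ln\pi_{pw}\ge-U\lambda$.

For an upper bound, take $\pi_{pw}=U^{-7}$ for all $w\ne p$. Then $\sum_w\pi_{pw}d_{pw}\le1$ for every $p$. Also $\varphi\le1$, and $\sum_wB_w\le U$ by Claim 17. So $\min_\pi Q_r\le4U$. There are $O(\lambda)$ levels. ∎

**Proof of Lemma 5.** We use the following consequence of the ellipsoid method [GLS88, Section 4.3]. Let a convex body have a known inner ball, a known outer ball and a polynomial-time membership test. Let $F$ be a concave function on it, with a known bound on $|F|$, that can be evaluated to any precision in polynomial time. Then a rational point of the body that maximizes $F$ to any given precision can be found in polynomial time. To see this, apply weak optimization to the hypograph of $F$ and move the result slightly towards the centre of the inner ball.

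By Claim 17, $Q_r$ is convex in $\pi$. Applying the above to $-Q_r(L,\cdot)$ on the polytope of clusterings lets us evaluate $\Phi$.

We apply it again to $\Phi$ on $K_t$. Membership in $K_t$ amounts to linear conditions and a test of positive semidefiniteness. It remains to exhibit an inner ball.

Call two points equivalent if their distance in $L_t^\circ$ is zero. Consider the affine space of shift-invariant pairs $(y,\tau)$ in which $\tau$ is symmetric and depends only on the equivalence classes, and in which both sides of (1) vanish on equivalent points. By Lemma 2, this space contains $K_t$.

Each linear inequality defining $K_t$ either holds identically on this space or has slack at least $1/(4n)$ at $L_t^\circ$. Moreover, for every vector $a$ on the classes with sum zero, $\sum_{i,j}a_ia_j\tau^\circ(i,j)\le-\|a\|^2/(4n)$. Within this space, $K_t$ therefore contains a ball of radius $1/\operatorname{poly}(U)$ around $L_t^\circ$. ∎

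## Appendix B. Unstable pairs

**Proof of Lemma 6.** Write $\partial Q_r/\partial\pi_{pw}=\ln\pi_{pw}+1+g_{pw}$. By Claim 17 and $0\le\varphi\le1$,
$$\Big(1-\frac1{2\lambda}\Big)d_{pw}\le g_{pw}\le d_{pw}+3.$$
At a minimum, moving mass within row $p$ cannot decrease the payoff. So there is $c_p>0$ such that $\pi_{pw}\ge c_pe^{-g_{pw}}$ for all $w$, with equality whenever $\pi_{pw}>U^{-7}$.

Let $Z_p=\sum_we^{-d_{pw}}\ge1$. If $d_{pw}\le2\lambda$, then $g_{pw}\ge d_{pw}-1$. Otherwise $g_{pw}\ge\lambda$. Hence $\sum_we^{-g_{pw}}\le eZ_p+1\le4Z_p$. Summing row $p$ gives $1\le U^{-6}+4c_pZ_p$, so $c_p\ge1/(8Z_p)$. We conclude that for all $p$ and $w$,
$$\pi_{pw}\ge\frac{e^{-3-d_{pw}}}{8Z_p}.$$

If $\tau(p,q)\le r$, then $|d_{qw}-d_{pw}|\le1$ and $Z_q\le eZ_p$. Thus
$$\min\{\pi_{pw},\pi_{qw}\}\ge\frac{e^{-5-d_{pw}}}{8Z_p}.$$
The points with $d_{pw}>2\lambda$ contribute at most $1/U\le Z_p/2$ to $Z_p$. Summing over the other points proves the lemma. ∎

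## Appendix C. Consequences

**Proof of Theorem 16.** We play the same game on a different set of points, with $o=0$. The parameters $U$ and $A$ are fixed below.

*The layouts.* As in [HN94], introduce a *literal* $(v,a)$ for each variable $v$ and each $0\le a\le W+1$. It represents the statement $x_v<a$. All literals $(v,0)$ are a single point $\bot$, and all literals $(v,W+1)$ are a single point $\top$. The set $P$ consists of the literals and enough *spare* points to make $|P|=U$.

We draw the arcs $(v,a)\to(v,a+1)$, and the arcs $\bot\to p\to\top$ for every spare point $p$. A constraint $x_u\ge a\Rightarrow x_v\ge b$ adds the arc $(v,b)\to(u,a)$. Repeated arcs are ignored, so $m\le U^2$. We may also turn a spare point into a *copy* of a literal by joining the two with arcs in both directions.

Let $K_t$ consist of the layouts with $y(\bot)=0$, $y(\top)=1$, and $\tau(p,q)\le y(q)-y(p)$ for every arc $p\to q$ present in turn $t$. These sets are nested, compact and convex.

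By feasibility there is no path from $\top$ to $\bot$. Place the strong components evenly on $[0,1]$ in a topological order, and let $\rho$ be the resulting distance. These positions, with $\tau^\circ=\rho/2+\mathbf 1[\rho\ne0]/(4U)$, form a layout satisfying Lemma 2.

For each $v$, the numbers $\mu(v,a)=y(v,a+1)-y(v,a)$, $0\le a\le W$, form a probability distribution. We define the centres using
$$\Psi=\Phi+A\sum_{v,a}\eta(\mu(v,a)).$$
This function varies by at most $R=O(U\lambda^2)+An\lambda$. Write $\mu_t$ for the distributions in $L_t$, and put $\mu_t^*=\max_{i<t}\mu_i$, with $\mu_0^*=0$.

The *weight* $\omega_t(\ell)$ of a literal is the number of its copies in turn $t$, counting the literal itself. The literals $\bot$ and $\top$ have weight $nW$ from the start. Before computing $L_t$, we add copies so that every other literal has weight
$$\omega_t(v,a)=1+\big\lceil W\big(\mu_t^*(v,a-1)+\mu_t^*(v,a)\big)\big\rceil.$$

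*The spare points suffice.* Following parents from any turn down to $0$ and applying the Cauchy–Schwarz inequality gives, for each $(v,a)$,
$$\mu_t^*\le(H+1)\Big(\mu_0+\sum_{0<i<t}\big(\sqrt{\mu_i}-\sqrt{\mu_{\operatorname{par}(i)}}\big)^2\Big).$$
By (3), $\operatorname{gap}_\eta(\alpha,\beta)\ge(\sqrt\alpha-\sqrt\beta)^2/8$. Lemma 10, applied to the turns before $t$, now yields
$$\sum_{v,a}\mu_t^*(v,a)=O(\lambda n+\lambda^2R/A)=O(n\lambda^3+U\lambda^4/A).$$
So the total weight needed in turn $t$ is at most $c(nW\lambda^3+UW\lambda^4/A)$, for an absolute integer constant $c$.

Take $A=2cW\lambda^4$, and let $U\ge8$ be the least integer with $U\ge2cnW\lambda^3$. By induction on $t$, the total weight never exceeds $U$. Also $U=O(nW\log^3(nW))$ and $R=O(U\lambda^2)$.

*The algorithm.* Let $P'$ be the set of literals. Let $X_t$ consist of the literals all of whose copies from turn $\operatorname{par}(t)$ lie in $Y_t$. Such a copy has the same position and distances as its literal in both $L_{\operatorname{par}(t)}$ and $L_t$. If two literals outside $X_t$ formed an unstable pair, then so would two of their copies outside $Y_t$, which is impossible. So Definition 7 applies, and $\omega_{\operatorname{par}(t)}(X_t)\le|Y_t|$.

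By Lemma 11, the increase of $h_t$ along any arc is between $1/2$ and $3/2$ times the increase of $y_t$. In particular, $h_t(\top)-h_t(\bot)\ge1/2$. Draw $\xi\in(0,1)$ uniformly, once. In turn $t$, let $x_v$ be the largest $a$ with
$$h_t(v,a)\le h_t(\bot)+\xi\big(h_t(\top)-h_t(\bot)\big).$$
Then $x_v\in\{0,\dots,W\}$. All constraints hold, because $h_t$ is non-decreasing along arcs.

*The recourse.* The functions $h_t$ do not depend on $\xi$. So $x_v=a$ in turn $t-1$ with probability at most $3\mu_{t-1}(v,a)$. This value survives turn $t$ unless $h$ changes at $\bot$, $\top$, $(v,a)$ or $(v,a+1)$. The expected cost of turn $t$ is therefore at most $3/W$ times the $\omega_t$-weight of the literals at which $h$ changes.

By Observation 12, the set $X_t$ is charged only in turns $t$ and $t+\operatorname{low}(t)$. In either turn its weight is at most $|Y_t|$ plus the number of copies created during $(t-\operatorname{low}(t),\,t+\operatorname{low}(t)]$. For a fixed value of $\operatorname{low}(t)$, these intervals are disjoint. By Lemma 10, the expected recourse is at most
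$$\frac6W\Big(\sum_t|Y_t|+HU\Big)=O(U\lambda^7/W)=O(n\log^{10}(nW)).\qquad∎$$
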